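\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,times}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathrm E}
\newcommand{\C}{\mathcal C}
\newcommand{\PP}{\mathcal P}
\newcommand{\EE}{\mathcal E}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\title{Dimension Reduction in $\ell_1$ and Gaussian Smoothing of Cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every $\ell_1$ metric on $n$ points embeds into $\ell_1^k$ with distortion
\[
O\Big(\sqrt{\log n}\cdot\big(\tfrac{\log\log k}{\log k}\big)^{1/4}\Big),
\]
for every $k$ between a fixed power of $\log n$ and $n$. In particular, for any fixed $0<a<1$, dimension
$2^{(\log n)^a}$ suffices for distortion $(\log n)^{1/2-a/4+o(1)}$. This is polynomially smaller than the
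distortion $\Theta(\sqrt{\log n})$ of embedding into Euclidean space, and it requires no assumption on the
metric. The lower bound of Brinkman and Charikar has $1/2$ in place of our exponent $1/4$; we do not close
this gap.

The proof rests on a method for smoothing all the cuts of a metric at once with Gaussian noise. We use it to
handle the scales of slow growth by a martingale of cut weights, and the remaining scales by rounding the
smoothed cuts.
\end{abstract}

\section{Introduction}

We study one question and develop one tool. The question is how much distortion must be paid in order to
represent $n$ points of $\ell_1$ by $k$ coordinates. The tool is a smoothing of cut metrics. It yields both
Euclidean and $\ell_1$ estimates, and our embedding needs both.

In Euclidean space, $O(\log n)$ coordinates suffice for constant distortion~\cite{JL}. For $\ell_p$ with
$1<p<\infty$, it was recently shown that $n^{o(1)}$ coordinates suffice~\cite{OAI-Lp}. The case of $\ell_1$,
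the space of cuts and flows, is different, and it has been understood mainly at the two ends of the range
of~$k$.

At the upper end, Newman and Rabinovich~\cite{NR}, improving on Schechtman~\cite{Sch}, showed that
$O(n/\epsilon^2)$ coordinates suffice for distortion $1+\epsilon$. Allowing a large distortion $D$ reduces
this to $O(n/D)$, by a result of Andoni, Naor and Neiman (see the survey~\cite{Naor}). At the lower end,
Chang, Naor and Ren~\cite{CNR}, completing a line of work that began with~\cite{ARV}, proved that every
$n$-point $\ell_1$ metric has Euclidean distortion $O(\sqrt{\log n})$. Together with~\cite{JL,FLM}, this gives
distortion $O(\sqrt{\log n})$ for $k=O(\log n)$. We know of no better published bound for any
$k\le n/\sqrt{\log n}$. An embedding that passes through Euclidean space cannot do better, as the Hamming
cube shows.

On the negative side, Brinkman and Charikar~\cite{BC} (see also~\cite{LN04,Regev}) proved that distortion
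$\Omega(\sqrt{\log n/\log k})$ may be necessary. The closest earlier result to ours is that of Brinkman,
Karagiozova and Lee~\cite{BKL}, who matched this bound for series-parallel graphs.

We show that for {\em every} $\ell_1$ metric the distortion decreases as a power of $\log k$. It is
$O(\sqrt{\log n}\,(\log\log k/\log k)^{1/4})$ for all $k\ge C\log^{16}n$. For example, with
$2^{\sqrt{\log n}}$ coordinates the distortion is $(\log n)^{3/8+o(1)}$, while the lower bound is
$(\log n)^{1/4}$. This falls short of determining the trade-off. The loss comes from the scales at which
balls grow unusually fast, and Section~\ref{sec:last} explains where it occurs.

Several ingredients of the proof have earlier sources. Sorting cuts by a notion of strength follows
\cite{BK,NR}. Charging each scale to the local growth of balls is the principle of measured
descent~\cite{KLMN}, and averaging over many scales comes from~\cite{LN05}. Our smoothing is a posterior mean
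for a Gaussian channel, and its error estimate is in the spirit of~\cite{GSV,Zadik}. Nonlinear rounding of
averaged cuts was recently used for metric cotype and Lipschitz extension~\cite{CWX,OAI-cotype}; see
also~\cite{Naor26}. Apart from standard probability, the proof uses only the cut decomposition of $\ell_1$
metrics, random partitions and random trees. In particular, it does not use~\cite{ARV} or~\cite{CNR}.

\section{Basics of Cut Metrics and Random Functions}

\subsection{Tame Functions}

Logarithms are binary unless written $\ln$. Throughout, we fix an integer $q$ such that $Q=2^q$ satisfies
\begin{equation}\label{eq:Q}
C_0\log^2 n\;\le\;Q\;\le\;n,
\end{equation}
where $C_0$ is a large absolute constant. The constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute and do
not depend on $C_0$.

A finite $\ell_1$ metric is a positive combination of cut metrics~\cite{DL}. We therefore regard the space
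$X$ as a subset of $\{0,1\}^{\C}$, where $\C$ is a finite set of nontrivial cuts with weights $\mu_S>0$, and
\[
d(x,y)=\sum_{S\in\C}\mu_S\,|x_S-y_S| .
\]
The closed ball of radius $r$ around $x$ in $X$ is denoted by $B(x,r)$. The coordinates of our embedding will
be independent copies of one random function.

\begin{definition}
A random function $F:X\to\R$ has {\em stretch} $M$ if $\E|F(x)-F(y)|\le M\,d(x,y)$ for all $x,y$. It
{\em separates} the pair $x,y$ if $\E|F(x)-F(y)|=\Omega(d(x,y))$. It is {\em tame} if every increment
$F(x)-F(y)$ can be written as $U+V$, where
\[
(\E U^2)^{1/2}=O(Q^3)\,d(x,y)\qquad\text{and}\qquad \E|V|=O(1/Q)\,d(x,y).
\]
\end{definition}

The {\em signed sum} of random functions $F_j$ is $\sum_j\varepsilon_jF_j$, where the $\varepsilon_j$ are
fresh independent uniform signs. By Jensen's inequality, it separates every pair that is separated by one of
the summands.

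\begin{claim}\label{cl:sample}
If some tame function of stretch $M$ separates all pairs, then $X$ embeds into $\ell_1^{Q^8}$ with distortion
$O(M)$.
\end{claim}
\begin{proof}
By~\cite{FRT}, with Steiner points removed as in~\cite{Gupta}, there is a random tree $T$ on the vertex set
$X$ with the following property. If each edge $uv$ is given length $d(u,v)$, then
$\E\,d_T(x,y)\le\Lambda\, d(x,y)$ for all $x,y$, where $\Lambda=O(\log n)$.

Let $F$ be the given function and let $K=Q^7$. Let $g(u,v)$ be $F(v)-F(u)$ truncated to the interval
$[-Kd(u,v),Kd(u,v)]$. Since $(|U|-a)_+\le U^2/a$, tameness gives
\[
\E|F(v)-F(u)-g(u,v)|=O(1/Q)\,d(u,v).
\]
Fix a root. Let $\tilde F(x)$ be the average over $T$ of the sum of $g$ along the path from the root to $x$.
As $g$ is antisymmetric, $\tilde F(y)-\tilde F(x)$ is the average sum of $g$ along the path from $x$ to $y$.
The same sum without truncation equals $F(y)-F(x)$. Hence $\tilde F$ is always $K\Lambda$-Lipschitz, and the
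increments of $F$ and $\tilde F$ differ by $O(\Lambda/Q)\,d(x,y)$ in expected absolute value.
By~(\ref{eq:Q}), $\tilde F$ has stretch $O(M)$ and separates all pairs.

Take $O(K\Lambda\log n)\le Q^8$ independent copies of $\tilde F$ as coordinates. By the Chernoff bound, with
positive probability all the $\ell_1$ distances are within a factor of $2$ of their expectations.
\end{proof}

\subsection{Reducing the Range of Distances}

Call the metric {\em normalized} if $\sum_S\mu_S\le1$.

\begin{claim}\label{cl:range}
Suppose that every normalized metric on at most $n$ points has a tame function of stretch $M$ that separates
all pairs at distance at least $n^{-5}$. Then every $\ell_1$ metric on $n$ points has a tame function of
stretch $M$ that separates all pairs.
\end{claim}
\begin{proof}
Let the {\em strength} of a cut be the least distance between two points on its opposite sides. A cut of
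strength less than $\tau$ crosses an edge of length less than $\tau$ in a fixed minimum spanning tree. So such
cuts have total weight at most $n\tau$.

Write $d=\sum_jd_j$, where $d_j$ consists of the cuts with strength in $[n^j,n^{j+1})$. After identifying
points at $d_j$-distance zero, $d_j/n^{j+2}$ is normalized. Let $F_j$ be the corresponding function,
multiplied by $n^{j+2}$, and let $F$ be the signed sum of the $F_j$. Since $d=\sum_j d_j$, the function $F$ is
tame and has stretch $M$.

Suppose that $n^a\le d(x,y)<n^{a+1}$. Then $d_j(x,y)=0$ for $j>a$, and the classes $j<a-2$ contribute at most
$n^{a-1}\le d(x,y)/2$. Thus some $j\in\{a-2,a-1,a\}$ satisfies
$d_j(x,y)\ge d(x,y)/6\ge n^{-5}\cdot n^{j+2}$, and $F_j$ separates $x,y$.
\end{proof}

\section{Dimension Reduction for $\ell_1$ Metrics}

\subsection{Light and Heavy Pairs}

Let $d$ be a normalized metric on at most $n$ points. Put $R_i=Q^{-i}$ for
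$0\le i\le\lfloor 5\log n/q\rfloor$. {\em Block} $i$ consists of the pairs with $R_i/Q<d(x,y)\le R_i$. Every
pair at distance at least $n^{-5}$ lies in some block. The {\em growth} at $x$ in block $i$ is
\[
L_i(x)=q+\ln\frac{|B(x,Q^6R_i)|}{|B(x,Q^{-5}R_i)|}.
\]
The sum over $i$ telescopes, and so
\begin{equation}\label{eq:growth}
\sum_iL_i(x)=O(\log n)\qquad\text{for every }x\in X.
\end{equation}

\begin{definition}
Fix a threshold $0<L\le\log n$, and let $\epsilon=10^{-4}$. A point $x$ is {\em $i$-light} if $L_i(x)\le L$.
Let $u_i(x)$ be the minimum of $R_i$ and the distance from $x$ to the set of $i$-light points (so
$u_i(x)=R_i$ if there are none). A pair $x,y$ in block $i$ is {\em light} if both $u_i(x)$ and $u_i(y)$ are
less than $\epsilon\, d(x,y)$. Otherwise it is {\em heavy}.
\end{definition}

\subsection{The Main Theorem}

\begin{theorem}\label{th:main}
There is an absolute constant $C$ such that, whenever $C\log^{16}n\le k\le n$, every $\ell_1$ metric on $n$
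points embeds into $\ell_1^k$ with distortion
\[
O\left(\sqrt{\log n}\cdot\Big(\frac{\log\log k}{\log k}\Big)^{1/4}\right).
\]
\end{theorem}

Here is the plan of the proof. If one builds a function for each block and adds them up, their stretches add
up as well. For light pairs this can be avoided. The function $\sum_S\mu_SW_Sx_S$ has stretch $1$ whenever the
random weights $W_S$ are positive and have mean $1$. We perturb it block by block, so that on small clusters
each perturbation just multiplies the weights by random factors of mean $1$. If these factors are rarely
negative, the stretch hardly changes. This condition limits the growth that a single block may have. Heavy
pairs are treated block by block, but by~(\ref{eq:growth}) each point takes part in few such blocks.

The two constructions give the following lemmas, which are proved in Section~\ref{sec:tech}.

\begin{lemma}\label{lem:light}
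There is a tame function of stretch $O\big(\sqrt{\log n/q}+\sqrt{L\ln q}\,\big)$ that separates all light
pairs.
\end{lemma}

\begin{lemma}\label{lem:heavy}
There is a tame function of stretch $O\big(\log n/\sqrt{qL}\,\big)$ that separates all heavy pairs.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take $q=\lfloor(\log k)/8\rfloor$. Then~(\ref{eq:Q}) holds if $C$ is large enough, and $Q^8\le k$. Take
$L=\log n/\sqrt{q\ln q}$. Both stretches above are then $O(\sqrt{\log n}\,(\ln q/q)^{1/4})$. The signed sum of
the two functions is tame and separates all pairs at distance at least $n^{-5}$. Now apply
Claims~\ref{cl:range} and~\ref{cl:sample}.
\end{proof}

\subsection{Some Consequences}

\begin{corollary}
For every fixed $0<a<1$, every $\ell_1$ metric on $n$ points embeds into $\ell_1$ of dimension
$2^{(\log n)^a}$ with distortion $O\big((\log n)^{1/2-a/4}(\log\log n)^{1/4}\big)$, where the constant depends
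on $a$.
\end{corollary}

On $\R^k$ with $k=\lfloor 2^{1/(p-1)}\rfloor$, the $\ell_1$ and $\ell_p$ norms differ by a factor of at most
$2$. This gives a bound for target spaces close to $\ell_1$.

\begin{corollary}
Let $n$ be large, let $1/\log n\le\eta\le1/(17\log\log n)$, and let $p=1+\eta$. Every $\ell_1$ metric on $n$
points embeds into $\ell_p$ with distortion $O\big(\sqrt{\log n}\,(\eta\log(1/\eta))^{1/4}\big)$.
\end{corollary}

For comparison, the lower bound of Lee and Naor~\cite{LN04} is $\Omega(\sqrt{\eta\log n})$.

\section{Smoothing Techniques}\label{sec:tech}

\subsection{Gaussian Smoothing of Cuts}

In this subsection we fix arbitrary weights $w_S\ge0$ and a nonempty set $Z\subseteq\{0,1\}^\C$. Put
\[
\|u\|_1=\sum_Sw_S|u_S|,\qquad \|u\|_2^2=\sum_Sw_Su_S^2,\qquad \rho(x,y)=\|x-y\|_1 .
\]
We work in the solid cube $[0,1]^\C$. There $\|x-y\|_2^2\le\rho(x,y)$, with equality if $x$ and $y$ are
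vertices. If $z$ is a vertex, then $\rho(\cdot,z)$ is an affine function on the cube.

Let $f$ be a smooth map from the cube to a Hilbert space. We write $\|f'(x)\|\le A$ if
$\|f'(x)u\|\le A\|u\|_1$ for all $u$, and $\|f''(x)\|\le A$ if $\|f''(x)(u,v)\|\le A\|u\|_1\|v\|_1$ for all
$u,v$. For any positive constants $c_z$ and $\lambda$,
\begin{equation}\label{eq:softmin}
f(x)=\ln\sum_{z\in Z}c_ze^{-\lambda\rho(x,z)}\qquad\text{satisfies}\qquad
\|f'\|\le\lambda,\quad\|f''\|\le\lambda^2 .
\end{equation}
Indeed, $f'(x)u$ is the mean of a random variable bounded by $\lambda\|u\|_1$, and $f''(x)(u,v)$ is the
covariance of two such variables.

We measure growth by the smooth quantities
\[
H_t(x)=-\ln\Big(\frac1{|Z|}\sum_{z\in Z}e^{-t\rho(x,z)}\Big),\qquad h_t(x)=H_{2t}(x)-H_t(x).
\]
As a function of $t\ge 0$, $H_t(x)$ is concave, nondecreasing, and vanishes at $0$. Hence $0\le h_t\le H_t$.
Also, for every nonempty $Z'\subseteq Z$,
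\begin{equation}\label{eq:H}
H_t(x)\le\ln\frac{|Z|}{|Z'|}+t\max_{z\in Z'}\rho(x,z).
\end{equation}

The next lemma provides a map that is Lipschitz from $\ell_1$ to $\ell_2$ and moves the vertices only a
little. Its coordinates are the smoothed cuts.

\begin{lemma}\label{lem:smooth}
For every $t>0$ there is a smooth map $b_t$ from the cube to itself such that, with the norm $\|\cdot\|_2$ on
the target,
\[
\|b_t'\|\le2\sqrt t,\qquad\|b_t''\|\le4t^{3/2},\qquad\text{and}\qquad
\rho(b_t(x),x)\le\frac{2h_t(x)}t\ \text{ for every vertex }x.
\]
\end{lemma}
\begin{proof}
Let $g_S$ be independent standard Gaussians, and put $G(z)=\sum_S\sqrt{w_S}\,g_Sz_S$. Define
\[
f(x)=\frac1{\sqrt t}\,\ln\sum_{z\in Z}\exp\big(\sqrt t\,G(z)-2t\rho(x,z)\big).
\]
Let $\bar z(x)$ be the mean of $z\in Z$ under the distribution proportional to the terms of this sum, and set
$b_t(x)=\E\,\bar z(x)$.

Since $\partial f(x)/\partial g_S=\sqrt{w_S}\,\bar z(x)_S$, Gaussian integration by parts gives
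\[
\sqrt{w_S}\,b_t(x)_S=\E[g_Sf(x)].
\]
Differentiate in $x$. The $g_S$ are orthonormal, so Bessel's inequality and~(\ref{eq:softmin}) give
\[
\|b_t'(x)u\|_2^2=\sum_S\big(\E[g_S\,f'(x)u]\big)^2\le\E\,(f'(x)u)^2\le4t\|u\|_1^2 .
\]
The bound on $b_t''$ follows in the same way from $\|f''\|\le 4t^{3/2}$.

Now let $x$ be a vertex, and consider the convex function
\[
\Phi(\kappa)=\E\ln\Big(\frac1{|Z|}\sum_{z\in Z}\exp\big(\sqrt t\,(G(z)-G(x))-\kappa t\rho(x,z)\big)\Big).
\]
As $\rho(x,\cdot)$ is affine, $\Phi'(2)=-t\rho(x,b_t(x))$. The variance of $G(z)-G(x)$ is $\rho(x,z)$, so
moving the expectation inside the logarithm gives $\Phi(3/2)\le-H_t(x)$. The logarithm of the sum is convex in
$g$, so $\Phi(2)$ is at least its value at $g=0$, which is $-H_{2t}(x)$. By convexity in $\kappa$,
\[
\tfrac t2\,\rho(x,b_t(x))=-\tfrac12\Phi'(2)\le\Phi(3/2)-\Phi(2)\le h_t(x).\qedhere
\]
\end{proof}

\subsection{The First Technique}

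We first combine the maps $b_t$ into a Euclidean embedding of one block. Its derivative is controlled by the
local growth, and it is switched off where the growth exceeds $L$.

\begin{lemma}\label{lem:psi}
Let $w$ and $Z$ be as above, and let $1\le L\le Q/4$. There is a smooth map $\Psi$ from the cube to a Hilbert
space with the following properties.
\begin{enumerate}
\item[(a)] $\|\Psi\|=O(Q^2)$ and $\|\Psi''\|=O(Q^{10})$ everywhere.
\item[(b)] $\|\Psi'(x)\|^2=O\big(q+\min\{L,H_{2Q^4}(x)\}\big)$ for every $x$.
\item[(c)] Let $x,y$ be vertices with $Q^{-2}\le\rho(x,y)\le Q$. Suppose that both $H_t(x)$ and $H_t(y)$ are
at most $L+t\rho(x,y)/400$ for all $t\le2Q^4$. Then $\|\Psi(x)-\Psi(y)\|\ge\rho(x,y)/250$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\gamma$ be a standard Gaussian vector for the norm $\|\cdot\|_2$, and regard
$\Theta(v)=(\cos\langle\gamma,v\rangle,\sin\langle\gamma,v\rangle)$ as an element of $L_2$. Then
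$\langle\Theta(v),\Theta(\tilde v)\rangle=e^{-\|v-\tilde v\|_2^2/2}$, and the first two derivatives of
$\Theta$ with respect to $\|\cdot\|_2$ are $O(1)$. Fix smooth functions $\alpha,\beta:\R\to[0,1]$ such that
$\alpha=0$ on $(-\infty,1/2]$, $\alpha=1$ on $[1,\infty)$, $\beta=1$ on $(-\infty,3]$, and $\beta=0$ on
$[4,\infty)$. Put $r_t(x)=(1+h_t(x))/t$.

Let $t$ range over the powers of $2$ in $[Q^{-1},Q^4]$, and $s$ over the powers of $2$ in $[Q^{-3},Q]$. The
map $\Psi$ is the orthogonal direct sum of the $O(q^2)$ maps
\[
\Psi_{t,s}(x)=s\cdot\alpha\Big(\frac{r_t(x)}s\Big)\cdot\beta\Big(\frac{H_t(x)}L\Big)\cdot
\Theta\Big(\frac{b_{2t}(x)}{\sqrt s}\Big).
\]
By~(\ref{eq:softmin}) and Lemma~\ref{lem:smooth}, the factors involving $\alpha$, $\beta$ and $\Theta$ have
first derivatives $O(1/s)$, $O(t/L)$ and $O(\sqrt{t/s})$, respectively. Their second derivatives are
$O((t+1/s)^2)$. Hence $\|\Psi_{t,s}\|\le Q$ and $\|\Psi_{t,s}''\|=O(Q^9)$, which gives~(a).

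For (b), note that $\Psi_{t,s}'(x)=0$ unless $s\le2r_t(x)$ and $H_t(x)\le4L$. Fix $t$ with $H_t(x)\le4L$, and
sum over $s$ the squared norms of the three terms of the derivative.
\begin{itemize}
\item The $\alpha$ term is $O(1)$, and it vanishes for all but two values of $s$.
\item The $\beta$ term is $O(st/L)$. It contributes $O((tr_t(x)/L)^2)=O(1)$, because $h_t(x)\le H_t(x)\le4L$.
\item The $\Theta$ term is $O(\sqrt{st})$. It contributes $O(tr_t(x))=O(1+h_t(x))$.
\end{itemize}
Let $t^*$ be the largest $t$ in the range with $H_t(x)\le4L$ (if there is none, $\Psi'(x)=0$). The sum of
$h_t(x)$ over $t\le t^*$ telescopes, and is at most $H_{2t^*}(x)\le\min\{8L,H_{2Q^4}(x)\}$. There are $O(q)$
values of $t$, and (b) follows.

For (c), write $\rho=\rho(x,y)$, and take the power of two $s$ with $\rho/200<s\le\rho/100$. It lies in the
allowed range. For $\tau\le2Q^4$ we have $r_\tau\le(1+H_\tau)/\tau\le2L/\tau+s/2$ at both $x$ and $y$. Thus
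\begin{equation}\label{eq:r}
r_\tau(x),\,r_\tau(y)\le s\qquad\text{whenever }4L/s\le\tau\le2Q^4 .
\end{equation}
Since $4L/s\le Q^4$, there is a least $t$ in the range with $r_{2t}(x),r_{2t}(y)\le s$.

If $t=1/Q$, then $r_t\ge Q\ge s$ everywhere, and $t\le1/s$. Otherwise, by minimality, $r_t>s$ at one of the
two points, and then $t<4L/s$ by~(\ref{eq:r}). So in both cases we may assume that $r_t(x)\ge s$ and
$t\le4L/s$. The latter implies $H_t(x)\le L+ts/2\le3L$. Hence both the $\alpha$ and the $\beta$ factor of
$\Psi_{t,s}(x)$ equal $1$.

By Lemma~\ref{lem:smooth}, $\|b_{2t}(x)-x\|_2^2\le2r_{2t}(x)\le2s$, and likewise for $y$. Since
$\|x-y\|_2^2\ge100s$, we get $\|b_{2t}(x)-b_{2t}(y)\|_2\ge7\sqrt s$. The two unit vectors
$\Theta(b_{2t}(x)/\sqrt s)$ and $\Theta(b_{2t}(y)/\sqrt s)$ therefore have inner product in $[0,1/2]$. The
first is at distance at least $\sqrt3/2$ from every multiple of the second. It follows that
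$\|\Psi_{t,s}(x)-\Psi_{t,s}(y)\|\ge s\sqrt3/2\ge\rho/250$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:light}]
If $L<q$ there are no light points, so assume $L\ge q$. Put
\[
M=\sqrt{\log n/q}+\sqrt{L\ln q},\qquad\sigma=\frac1{C_1M},
\]
where $C_1\ge1$ is an absolute constant chosen below. Note that $1\le M=O(\log n)$ and $L\le Q/4$.

We split the block indices into residue classes modulo $20$, and build a function $G$ for each class. The
required function is $1/\sigma$ times the signed sum of these twenty functions. Fix a class. From now on $i$
ranges over this class, and $i^+=i+20$.

\medskip\noindent{\bf The construction.}
For every $\Delta>0$, an $n$-point metric has a random partition into clusters of diameter at most $\Delta$
that splits each pair $x,y$ with probability $O(\log n)\,d(x,y)/\Delta$~\cite{Bartal}. Take such partitions
with $\Delta=Q^5R_i$, for all $i$ in the class and for the successor $i^+$ of the last one, and refine each by
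the preceding ones. We get nested partitions $\PP_i$ whose clusters have diameter at most $Q^5R_i$, and
\begin{equation}\label{eq:split}
\Pr[\PP_i\text{ splits }x,y]=O(\log n)\,\frac{d(x,y)}{Q^5R_i}.
\end{equation}
Let $Y_i(x)$ be the cluster of $x$ in $\PP_i$. Choose a center in each cluster, depending only on the
partitions.

Every cluster $Y$ receives a vector of weights $W^Y\in\R^\C$. In the first partition all weights equal $1$.
Suppose that $Y\in\PP_i$ has received its weights. Its {\em active} weights are $A^Y_S=W^Y_S$ if
$0<W^Y_S\le Q$, and $A^Y_S=0$ otherwise. For all $x,y$ in the cube, put
\[
\rho_Y(x,y)=\sum_S\mu_SA_S^Y|x_S-y_S|\;\le\;Q\,d(x,y).
\]
Apply Lemma~\ref{lem:psi} with $w_S=\mu_SA^Y_S/R_i$ and $Z=Z_Y=\{z\in X:d(z,Y)\le2R_i\}$. Let $\Psi_Y$ be
$R_i$ times the resulting map. We measure its derivatives with respect to $\rho_Y$. Then
$\|\Psi_Y\|=O(Q^2R_i)$ and $\|\Psi_Y''\|=O(Q^{10}/R_i)$, while the bound~(b) is unchanged.

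Let $\langle\gamma_Y,\cdot\rangle$ be a fresh standard Gaussian functional on the target space of $\Psi_Y$.
Define
\[
\varphi_i(x)=\sigma\langle\gamma_Y,\Psi_Y(x)\rangle\qquad(x\in Y).
\]
A cluster $Y'\subseteq Y$ of $\PP_{i^+}$ with center $p$ receives the weights
\begin{equation}\label{eq:update}
W_S^{Y'}=W_S^Y+\frac\sigma{\mu_S}\Big\langle\gamma_Y,\frac{\partial\Psi_Y}{\partial x_S}(p)\Big\rangle .
\end{equation}
Finally, let
\[
G(x)=\sum_S\mu_Sx_S+\sum_i\varphi_i(x).
\]

\medskip\noindent{\bf The weights.}
Given the partitions and the earlier Gaussians, the increment in~(\ref{eq:update}) is a centered Gaussian. Its
standard deviation is at most $\sigma\|\Psi_Y'(p)\|A^Y_S$.

Let $x\in Y'$. Then $B(x,Q^{-5}R_i)\subseteq Z_Y\subseteq B(x,Q^6R_i)$. As $Y'$ has diameter at most
$Q^{-15}R_i$, the smaller ball lies within $\rho_Y$-distance $2Q^{-4}R_i$ of $p$. By~(\ref{eq:H}),
$H_{2Q^4}(p)\le L_i(x)+4$. Recall that $q\le L$ and $q\le L_i(x)$. So by~(b) there is an absolute constant
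$C_2$ such that
\[
\sigma^2\|\Psi_Y'(p)\|^2\le v_i(x):=C_2\sigma^2\min\{L,L_i(x)\},\qquad\text{and}\qquad
\sigma^2\|\Psi_Y'\|^2\le C_2\sigma^2L\ \text{ everywhere.}
\]
Using~(\ref{eq:growth}), we choose $C_1$ so large that
\begin{equation}\label{eq:v}
C_2\sigma^2L\le\frac1{4\ln q}\le1\qquad\text{and}\qquad\sum_iv_i(x)\le\frac q{100}.
\end{equation}

Fix the partitions, a point $x$ and a cut $S$. Write $W_i$ and $A_i$ for the weight and the active weight of
$S$ in $Y_i(x)$. We claim that, for every partition $\PP_i$ including the last one,
\begin{equation}\label{eq:weights}
\E W_i^2\le\sqrt Q\qquad\text{and}\qquad0.9\le\E A_i\le\E|W_i|\le1.1 .
\end{equation}
Indeed, $(W_i)$ is a martingale of mean $1$, and $\E W_{i^+}^2\le(1+v_i(x))\,\E W_i^2$. Hence
$\E W_i^2\le e^{q/100}\le\sqrt Q$.

Next, $W_{i^+}=W_i+A_i\chi$, where $\chi$ is conditionally a centered Gaussian of variance at most
$v=v_i(x)$. By Cauchy--Schwarz and~(\ref{eq:v}),
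\[
\E(1+\chi)_-\le\E[\chi^2\,1_{\chi<-1}]\le2v\,e^{-1/(4v)}\le2v/q .
\]
Since $A_i$ is either $0$ or $W_i$, this gives $\E(W_{i^+})_-\le\E(W_i)_-+(2v_i(x)/q)\,\E A_i$. Let
$N=\max_i\E(W_i)_-$. As $\E A_i\le\E(W_i)_+\le1+N$, summing over $i$ gives $N\le(1+N)/50$. Therefore
$\E|W_i|\le1+2N\le1.1$. Finally, $\E A_i\ge\E(W_i)_+-\E W_i^2/Q\ge0.9$. This proves~(\ref{eq:weights}).

\medskip\noindent{\bf Stretch and tameness.}
Fix $x\ne y$. Put $\delta=d(x,y)$ and $\Delta_i=\varphi_i(x)-\varphi_i(y)$. Let $\EE_i$ be the event that
$\PP_i$ does not split $x,y$.

Conditioned on any partitions, $\E|\Delta_i|=O(Q^2R_i)$. Hence by~(\ref{eq:split}),
\begin{equation}\label{eq:apart}
\E\big[|\Delta_i|\,1_{\overline{\EE_i}}\big]=O(\delta/Q^2).
\end{equation}
On $\EE_i$, the variable $\Delta_i$ is conditionally Gaussian with standard deviation at most $\rho_Y(x,y)$,
where $Y=Y_i(x)$. So, conditioned on any partitions for which $\EE_i$ holds,
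\begin{equation}\label{eq:together}
\E|\Delta_i|\le1.1\,\delta\qquad\text{and}\qquad\E\Delta_i^2\le Q^2\delta^2 .
\end{equation}

Call $i$ {\em fine} if $\delta\ge Q^4R_i$, {\em coarse} if $\delta\le R_{i^+}=Q^{-20}R_i$, and {\em middle}
otherwise. The class has at most two middle indices. For fine $i$ we have
$\E|\Delta_i|=O(Q^2R_i)=O(\delta/Q^2)$.

For coarse $i$, let $Y=Y_i(x)$ and $Y'=Y_{i^+}(x)$, and let $p$ be the center of $Y'$. Put
\[
I_i=\sum_S\mu_S(W_S^{Y'}-W_S^Y)(x_S-y_S)=\sigma\langle\gamma_Y,\Psi_Y'(p)(x-y)\rangle .
\]
On $\EE_{i^+}$, the segment from $x$ to $y$ lies within $\rho_Y$-distance $Q^{-14}R_i$ of $p$. Thus
\[
\|\Psi_Y(x)-\Psi_Y(y)-\Psi_Y'(p)(x-y)\|=O(Q^{10}/R_i)\cdot Q^{-14}R_i\cdot Q\delta=O(\delta/Q^3).
\]
The event $\EE_{i^+}$ fails with probability $O(Q^{-5}\log n)$. Conditioned on any partitions,
$\E|I_i|\le1.1\,\delta$, for the same reason as in~(\ref{eq:together}). Combining these facts
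with~(\ref{eq:apart}) and~(\ref{eq:together}), we get $\E|\Delta_i-I_i|=O(\delta/Q^2)$.

The coarse indices form an initial segment of the class, so the sum of the $I_i$ telescopes. Let $W$ be the
weights of the cluster of $x$ in the first partition after this segment. Then $G(x)-G(y)=U+V$, where
\[
U=\sum_S\mu_SW_S(x_S-y_S)+\sum_{i\text{ middle}}\Delta_i1_{\EE_i}\qquad\text{and}\qquad
\E|V|=O(\delta\log n/Q^2).
\]
By~(\ref{eq:weights}) and~(\ref{eq:together}), $\E|U|\le4\delta$ and $(\E U^2)^{1/2}\le3Q\delta$. Since
$1/\sigma=O(M)=O(\log n)$, it follows from~(\ref{eq:Q}) that $G/\sigma$ is tame and has stretch $O(M)$.

\medskip\noindent{\bf Separation.}
Let $x,y$ be a light pair in a block $i$ of the class, and let $\delta=d(x,y)$. Choose $i$-light points
$\tilde x$ and $\tilde y$ within distance $\epsilon\delta$ of $x$ and $y$, respectively.
By~(\ref{eq:split}), $\EE_i$ has probability at least $1/2$. Fix partitions for which it holds, and let $Y$ be
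the common cluster.

Consider the event $\mathcal G$ that
\[
\rho_Y(x,y)\ge Q^{-2}R_i\qquad\text{and}\qquad
\rho_Y(x,y)\ge400\max\{\rho_Y(x,\tilde x),\rho_Y(y,\tilde y)\}.
\]
Outside $\mathcal G$ we have $\rho_Y(x,y)\le\delta/Q+400\,(\rho_Y(x,\tilde x)+\rho_Y(y,\tilde y))$. So
by~(\ref{eq:weights}),
\[
\E[\rho_Y(x,y)1_{\mathcal G}]\ge0.9\,\delta-\delta/Q-880\,\epsilon\delta\ge\delta/2 .
\]
We have $B(\tilde x,Q^{-5}R_i)\subseteq Z_Y\subseteq B(\tilde x,Q^6R_i)$. Taking $Z'$ in~(\ref{eq:H}) to be
the smaller ball, we get for all $t\le2Q^4$
\[
H_t(x)\le L_i(\tilde x)-q+2+t\rho_Y(x,\tilde x)/R_i\le L+t\rho_Y(x,\tilde x)/R_i ,
\]
and likewise for $y$. Also $\rho_Y(x,y)\le QR_i$. Hence on $\mathcal G$ the hypotheses of
Lemma~\ref{lem:psi}(c) hold, and $\|\Psi_Y(x)-\Psi_Y(y)\|\ge\rho_Y(x,y)/250$. It follows that
$\E|\Delta_i|=\Omega(\sigma\delta)$.

The terms of $G(x)-G(y)$ that come after $\Delta_i$ have conditional mean zero. Given the terms that come
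before it, $\Delta_i$ is symmetric. By Jensen's inequality, $\E|G(x)-G(y)|\ge\E|\Delta_i|$. Thus $G/\sigma$
separates $x,y$.
\end{proof}

\subsection{The Second Technique}

Here we round the smoothed cuts. After rounding, only a few cuts are undecided at any point, and
Cauchy--Schwarz turns the Euclidean estimate of Lemma~\ref{lem:smooth} into an $\ell_1$ estimate.

\begin{proof}[Proof of Lemma~\ref{lem:heavy}]
We build independent functions $F_i$, one for each block, and let $F=\sum_iF_i$. Fix $i$, and write $R=R_i$
and $u=u_i$.

\medskip\noindent{\bf Rounding.}
Apply Lemma~\ref{lem:smooth} with $w=\mu$ and $Z=X$, so that $\rho=d$. Choose $t$ uniformly among the $q$
powers of $2$ in $[Q^2/R,Q^3/R)$. For $x\in X$, the sum of $h_t(x)$ over these values telescopes to
\begin{equation}\label{eq:sumh}
H_{Q^3/R}(x)-H_{Q^2/R}(x)\le\ln\frac{|B(x,R)|+ne^{-Q^2}}{e^{-1}|B(x,Q^{-3}R)|}\le L_i(x).
\end{equation}
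Define $c(x)\in[0,1]^\C$ by truncating each coordinate of $3b_t(x)-1$ to $[0,1]$. Call a cut $S$
{\em undecided} at $x$ if $|b_t(x)_S-x_S|>1/3$. For every other cut, $c(x)_S=x_S$. The cuts undecided at $x$
have total weight at most $6h_t(x)/t$. Since $h_t(x)\le H_t(x)\le\ln n$, this is at most $R/(4Q)$.

Let $x,y\in X$ and $\delta=d(x,y)$. By Lemma~\ref{lem:smooth}, $\|c(x)-c(y)\|_2\le6\sqrt t\,\delta$. The cuts
decided at both points contribute at most $\delta$ to $\|c(x)-c(y)\|_1$. Applying Cauchy--Schwarz to the other
cuts, we get
\[
\|c(x)-c(y)\|_1\le\delta+6\sqrt t\,\delta\cdot\sqrt{6\,(h_t(x)+h_t(y))/t}\,.
\]
The factors of $t$ cancel. Averaging over $t$, and using~(\ref{eq:sumh}) and $L_i\ge q$,
\begin{equation}\label{eq:c}
\E\|c(x)-c(y)\|_1=O\Big(\delta\sqrt{(L_i(x)+L_i(y))/q}\,\Big).
\end{equation}

\medskip\noindent{\bf The construction.}
Let $s$ range over the powers of $2$ in $[R/Q^2,R]$. Let $\theta_s$ be uniform in $[0,2\pi)$, and let
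$\xi_{s,S}$ be the difference of two independent Poisson variables of mean $\mu_S/(2s)$. All these variables
are independent of each other and of $t$. Let $\omega:\R\to[0,1]$ be a $2$-Lipschitz function that equals $1$
on $[1,2]$ and vanishes outside $(1/2,4)$. Put
\[
a_s(x)=\sum_S\xi_{s,S}\,c(x)_S,\qquad f_s(x)=s\cos(\theta_s+a_s(x)),\qquad
F_i(x)=\sum_s\omega\Big(\frac{u(x)}s\Big)f_s(x).
\]

\medskip\noindent{\bf Stretch and tameness.}
We have $\E|\xi_{s,S}|\le\E\xi_{s,S}^2=\mu_S/s$. So, given $t$,
\[
\E|f_s(x)-f_s(y)|\le\|c(x)-c(y)\|_1,\qquad
\E(f_s(x)-f_s(y))^2\le s\|c(x)-c(y)\|_2^2\le36\,Q^3\delta^2 .
\]
At most six values of $s$ contribute to $F_i(x)-F_i(y)$, and they are not random. Since $u$ is $1$-Lipschitz
and $|f_s|\le s$, each contributes at most $|f_s(x)-f_s(y)|+2\delta$. There are $O(\log n)$ blocks, so $F$ is
tame, with $V=0$.

If $x$ and $y$ are both $i$-light, then $u(x)=u(y)=0$, and $F_i$ vanishes at both points. Otherwise
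$L_i(x)+L_i(y)>L$, and~(\ref{eq:c}) gives
\[
\E|F_i(x)-F_i(y)|=O\Big(\delta\cdot\frac{L_i(x)+L_i(y)}{\sqrt{qL}}\Big).
\]
Summing over $i$ and using~(\ref{eq:growth}), we see that $F$ has stretch $O(\log n/\sqrt{qL})$.

\medskip\noindent{\bf Separation.}
Let $x,y$ be a heavy pair in block $i$, say with $u(x)\ge\epsilon\delta$. Take the power of two $s$ with
$s\le u(x)<2s$. Then $\epsilon\delta/2<s\le R$, so $s$ lies in the allowed range. Put
$\omega_0=\omega(u(y)/s)$ and $a=a_s(x)-a_s(y)$.

Every other term of $F$ has mean zero over its own phase. So by Jensen's inequality, and then by averaging
over $\theta_s$,
\[
\E|F(x)-F(y)|\ge\E|f_s(x)-\omega_0f_s(y)|=\frac{2s}\pi\,\E|e^{\mathrm ia}-\omega_0|
\ge\frac s\pi\,\E|e^{\mathrm ia}-1|\ge\frac s\pi\,(1-\E\cos a).
\]
The middle inequality holds because $1-\omega_0\le|e^{\mathrm ia}-\omega_0|$. Given $t$, the characteristic
function of the Poisson variables gives
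\[
\E\cos a=\exp\Big(-\frac1s\sum_S\mu_S\big(1-\cos(c(x)_S-c(y)_S)\big)\Big).
\]
The cuts with $x_S\ne y_S$ that are decided at both points have total weight at least
$\delta-R/(2Q)\ge\delta/2$. Each of them has $|c(x)_S-c(y)_S|=1$, and $1-\cos1>2/5$. Hence
$\E\cos a\le e^{-\delta/(5s)}$, and $\E|F(x)-F(y)|=\Omega(\min\{s,\delta\})=\Omega(\delta)$.
\end{proof}

\subsection{Additional Remarks}\label{sec:last}

\subsubsection{The Range of Interest}
If $L=q/2$, then there are no light points, and the second technique alone gives distortion
$O(\log n/\log k)$. This is weaker than Theorem~\ref{th:main} as long as $\log k\le(\log n)^{2/3-\Omega(1)}$,
and it is trivial for $\log k\le\sqrt{\log n}$. The contribution of Theorem~\ref{th:main} lies in the range
where the two techniques must be combined.

\subsubsection{The Remaining Gap}
The term $\sqrt{\log n/q}$ in Lemma~\ref{lem:light} is of the order of the Brinkman--Charikar bound. So the
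first technique would be optimal if all points were light for $L=\log n/(q\ln q)$. The difficulty is a block
whose growth exceeds this threshold. There the Gaussian factors in~(\ref{eq:update}) would often be negative,
and the second technique, which replaces them, pays for each such block separately. We do not know whether
the exponent $1/4$ in Theorem~\ref{th:main} can be raised to $1/2$.

\end{document}
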